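\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title{Closed Hamiltonian stationary Lagrangian surfaces of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lee and Wang obtained Hamiltonian stationary Lagrangians by rotating real
quadrics, so that the Lagrangian angle is a linear function of the rotation
parameter. We keep the linear angle and give up the rotational symmetry. In this
way we determine all topological types of closed Hamiltonian stationary surfaces
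in $\C^2$: a closed connected surface admits a Hamiltonian stationary Lagrangian
immersion if and only if it has even Euler characteristic and is not a sphere.
The same method gives closed Hamiltonian stationary surfaces in $\C^2$ which are
immersed except at finitely many Schoen--Wolfson cones of any prescribed type.
This answers a question of Gaia, Orriols and Rivi\`ere.
\end{abstract}

\section{Introduction}

Hamiltonian stationary Lagrangians are the critical points of volume under
Hamiltonian deformations. They were introduced by Oh \cite{oh}, and they are the
surfaces produced by the Lagrangian minimization theory of Schoen and Wolfson
\cite{sw}. In $\C^2$ they play a role similar to that of constant mean curvature
surfaces in $\R^3$: both classes contain closed surfaces, although there are no
closed minimal surfaces. For constant mean curvature, tori were found by Wente
\cite{we} and surfaces of every higher genus by Kapouleas \cite{ka1,ka2}. In this
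article we settle the corresponding existence problem for Hamiltonian stationary
surfaces.

We work in $\C^2$ with its Euclidean metric, its complex structure $J$ and the
symplectic form $\frac i2\sum dz_j\wedge d\bar z_j$. On an oriented Lagrangian
surface the Lagrangian angle $\theta$ is defined by
$dz_1\wedge dz_2=e^{i\theta}dA$, and the mean curvature vector is
$H=J\nabla\theta$. A change of orientation adds $\pi$ to $\theta$, so the form
$d\theta$ is defined on non-orientable surfaces as well.

\begin{dfn}
A Lagrangian immersion is Hamiltonian stationary if $d\theta$ is a harmonic
one-form for the induced metric.
\end{dfn}

The simplest closed examples are products of two circles \cite{oh}. Other tori
were found by Castro and Urbano \cite{cu}, and H\'elein and Romon \cite{hr}
described all of them; see also Anciaux \cite{an}. Lee and Wang \cite{lw1,lw2}
studied the surfaces
\begin{equation}\label{lw}
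\{(x_1e^{i\lambda_1s},x_2e^{i\lambda_2s}) :\ s,x_1,x_2\in\R,\
\lambda_1x_1^2+\lambda_2x_2^2=C\}
\end{equation}
and their higher dimensional analogues. These are Hamiltonian stationary because
their angle is $(\lambda_1+\lambda_2)s$ plus a constant. Positive integer weights
give tori and Klein bottles, which also appear in the work of Mironov \cite{mi}.
On a surface of negative Euler characteristic the form $d\theta$ must have zeros.
The constructions above then yield branched covers, and we know of no earlier
immersed example. We prove:

\begin{thm}\label{thm1}
A closed connected surface $\Sigma$ admits a Hamiltonian stationary Lagrangian
immersion into $\C^2$ if and only if $\chi(\Sigma)$ is even and $\Sigma$ is not a
sphere. The immersion can be chosen real analytic and generically one-to-one.
\end{thm}

Thus every orientable surface of positive genus occurs. The sphere is the only
closed surface which has Lagrangian immersions but no Hamiltonian stationary
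ones.

For coprime integers $p>q\ge1$, the weights $(p,-q)$ and the level $C=0$ in
(\ref{lw}) give the cones of Schoen and Wolfson. Those with $p-q=1$ are the
singularity models of minimizers \cite{sw}, and Gaia, Li and Orriols \cite{glo}
recently showed that each of them minimizes area among Lagrangian discs.

\begin{dfn}\label{def2}
A conformal Lagrangian map $F$ has a Schoen--Wolfson singularity of type $(p,q)$
at a point if, in an isothermal coordinate $re^{i\varphi}$ centered there,
\[
F=F(0)+r^{\sqrt{pq}}\big(e^{ip\varphi}A+e^{-iq\varphi}B\big)+O(r^m)
\]
for some $m>\sqrt{pq}$, with the corresponding estimates for derivatives. Here
$A,B\in\C^2$ are Hermitian orthogonal and $p|A|^2=q|B|^2>0$.
\end{dfn}

Wolfson \cite{wo} showed that conical singularities occur on some minimizers in
K3 surfaces. In $\C^2$, minimization produces no closed surfaces. Gaia, Orriols
and Rivi\`ere \cite{gor} constructed Hamiltonian stationary discs with such
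singularities and asked in their list of open problems whether closed surfaces of
this kind can be constructed. They can.

\begin{thm}\label{thm2}
For all coprime integers $p>q\ge1$ there are a closed connected Riemann surface
$\Sigma$, a nonempty finite set $Z\subset\Sigma$ and a continuous map
$F:\Sigma\to\C^2$ with the following properties. On $\Sigma\setminus Z$ the map
$F$ is a conformal Hamiltonian stationary Lagrangian immersion. At each point of
$Z$ it has a Schoen--Wolfson singularity of type $(p,q)$. The area of $F$ is
stationary under all Hamiltonian deformations, including those which move the
singular points.
\end{thm}

As in (\ref{lw}), we make the Lagrangian angle a linear function of a coordinate
$s$. The problem then becomes linear, a fact which underlies \cite{hr,an,gor},
and the surfaces of Lee and Wang are its separated solutions. We deform a
rectangular piece of one of these surfaces by changing a boundary condition or by
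attaching a conical end. We then solve a period problem and reflect, following
the scheme used by Lawson \cite{la} and Karcher \cite{kar} for minimal surfaces.
The main new ingredient is a complex valued first eigenfunction with values in a
quadrant. Its positivity both solves the period problem and excludes branch
points.

The general construction is given in \S2. Theorem \ref{thm1} is proved in \S3 and
Theorem \ref{thm2} in \S4.

\section{Surfaces with Linear Lagrangian Angle}

\subsection{The construction}

Let $u=u_1+iu_2$ be a complex valued solution of
\begin{equation}\label{helm}
u_{ss}+u_{tt}+u=0
\end{equation}
on a simply connected domain in the $(s,t)$-plane, and put $\alpha=u_s+iu$.
Define $F=(F_1,F_2)$ by
\begin{equation}\label{defF}
F_1=e^{is}u,\qquad
dF_2=e^{2is}*d\bar F_1=e^{is}(-\bar u_t\,ds+\bar\alpha\,dt).
\end{equation}
The last form is closed by (\ref{helm}), so $F_2$ is determined up to a constant.
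We have
\[
F_s=e^{is}(\alpha,-\bar u_t),\qquad F_t=e^{is}(u_t,\bar\alpha).
\]
These vectors are Hermitian orthogonal and have equal length, and their
determinant is $e^{2is}(|\alpha|^2+|u_t|^2)$. Since $s$ is harmonic for every
conformal metric, we obtain the following.

\begin{pro}\label{pro1}
The map $F$ is an immersion exactly where $(\alpha,u_t)\ne(0,0)$, that is, where
$dF_1\neq0$. There it is conformal, Lagrangian and Hamiltonian stationary, with
$\theta=2s$.
\end{pro}

\begin{rem}
If $u=e^{i\mu s}k(t)$ with $k$ real, $k''=(\mu^2-1)k$ and $\mu\ne1$, then
\begin{equation}\label{sep}
F=\Big(k\,e^{i(1+\mu)s},\ \frac{ik'}{1-\mu}\,e^{i(1-\mu)s}\Big).
\end{equation}
Up to a unitary map this is a piece of {\rm(\ref{lw})} with weights $1\pm\mu$.
\end{rem}

\subsection{An eigenvalue problem}

Fix $0\le\kappa<\pi/2$, $a>\pi$ and $b>0$. Let $R=(0,a)\times(-b,0)$ and
$P=(\ell,0)$. We use two kinds of polygon $D$, each with five sides.

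\medskip
\noindent{\it Type I.} Here $D=R$ and $0<\ell<a$. The point $P$ divides the top
of $R$ into two sides. The side $[\ell,a]\times\{0\}$ is called free. The side
$[0,\ell]\times\{0\}$ and the bottom are called Dirichlet sides.

\medskip
\noindent{\it Type II.} Here $\kappa>0$ and $0<\ell<w<\pi/2$. We attach the strip
$S=(0,w)\times(0,\infty)$ to $R$ along the gap $(0,\ell)\times\{0\}$. The vertical
sides are the left side $\{0\}\times[-b,\infty)$, the right side
$\{a\}\times[-b,0]$, and $\{w\}\times[0,\infty)$. One horizontal side is the
bottom. The other runs from $(a,0)$ to $P$ and returns to $(w,0)$ along the upper
edge of the slit. Both are Dirichlet sides. We put $\nu=\pi/2w>1$.

\medskip
To each vertical side $s=s_0$ we assign an angle $\kappa_0$. It is $0$ on the left
side, $\kappa$ on the right side, and $\pi/2$ on the side $s=w$. Let $V$ be the
real Hilbert space of all $u\in H^1(D,\C)$ which vanish on the Dirichlet sides and
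take values in $e^{i\kappa_0}\R$ on each vertical side. Set
\[
\Lambda=\inf_{u\in V\setminus\{0\}}\frac{\int_D|\nabla u|^2}{\int_D|u|^2}.
\]
We also allow the limiting values $\ell=a$ in type I and $\ell=0$ in type II. In
these cases $u$ vanishes on the whole top of $R$.

The function
\begin{equation}\label{u0}
u_0=e^{i\kappa s/a}\sin(-\pi t/b)\quad\text{on }R,
\end{equation}
extended by zero, lies in $V$. On each vertical segment of $R$ we have
$\int|u_t|^2\ge(\pi/2b)^2\int|u|^2$. On each horizontal segment of $S$ we have
$\int|u_s|^2\ge\nu^2\int|u|^2$. Hence, with $\nu=\infty$ in type I,
\begin{equation}\label{bounds}
\min\{\nu^2,\pi^2/4b^2\}\le\Lambda\le\kappa^2/a^2+\pi^2/b^2.
\end{equation}

\medskip
\noindent{\it Existence and continuity.}
Piecewise linear stretching identifies the domains for different $a$ and $b$. The
spaces $V=V_\ell$ are then closed subspaces of one $H^1$ space. If
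$\ell_k\to\ell$, weak limits of elements of $V_{\ell_k}$ lie in $V_\ell$.
Conversely, every element of $V_\ell$ is a strong limit of such elements, because
a point has zero capacity.

Suppose that $\Lambda<\nu^2$ at the limiting parameters, and that
$u^k\in V_{\ell_k}$ have unit $L^2$ norm and energies tending to
$\Lambda'\le\Lambda$. Along a subsequence write $u^k=u+v^k$ with
$v^k\rightharpoonup0$. Then $v^k\to0$ in $L^2(R)$. In type II the inequality on
$S$ gives
\[
\Lambda'\ge\Lambda\|u\|_{L^2}^2+\nu^2\limsup\|v^k\|_{L^2}^2 .
\]
In both types it follows that $\Lambda'=\Lambda$, that $u$ is a minimizer, and
that $u^k\to u$ in $H^1$. So wherever $\Lambda<\nu^2$, the infimum is attained and
is continuous in $(\ell,a,b)$.

Extension by zero across the bottom shows that $\Lambda$ decreases in $b$. The
decrease is strict when $\Lambda<\nu^2$, since a minimizer is analytic and does
not vanish identically in $R$. By (\ref{bounds}) there is a unique $b=b(\ell,a)$
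with $\Lambda=1$, and it is continuous. We fix this $b$ from now on. Minimizers
then solve (\ref{helm}). For the limiting values of $\ell$ they are the real
multiples of $u_0$, by separation of variables.

\medskip
\noindent{\it Positivity.}
Let $\ell$ be a non-limiting value and $u$ a minimizer. On a vertical side, the
imaginary part of $e^{-i\kappa_0}u$ vanishes and its real part satisfies the
Neumann condition. Thus $u$ extends across that side by
\begin{equation}\label{refl}
u(2s_0-s,t)=e^{2i\kappa_0}\,\overline{u(s,t)}.
\end{equation}
It extends oddly across Dirichlet sides and evenly across the free side. In
particular $u$ is smooth up to the boundary, except at $P$.

The function $\hat u=|u_1|+i|u_2|$ lies in $V$ and is also a minimizer. By the
strong maximum principle, each of $|u_1|,|u_2|$ is positive or identically zero.
If $\kappa>0$, then $\re(e^{-i\kappa}\hat u)$ is a positive solution with Neumann
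condition on the right side. It is positive on the interior of that side by
Hopf's lemma. Since $u\in e^{i\kappa}\R$ there, $u_1$ and $u_2$ are both nonzero
and have the same sign. If $\kappa=0$ and $u_2\not\equiv0$, then $|u_2|$ is a real
minimizer with zero Dirichlet and Neumann data on the vertical sides, contrary to
Hopf's lemma.

So the real part of a minimizer never vanishes in $D$, and the minimizer is unique
up to a real factor. We normalize it by $\|u\|_{L^2}=1$ and $u_1>0$. Then $u_2>0$
if $\kappa>0$, and $u_2\equiv0$ if $\kappa=0$. By the compactness above, $u$
depends continuously on $(\ell,a)$ in $H^1$, up to and including the limiting
value of $\ell$. By reflection and interior estimates it also depends continuously
in $C^\infty$ on compact subsets of $\overline D\setminus\{P\}$.

Apply the strong maximum principle and Hopf's lemma to $u_1$ and, near a vertical
side, to the even extension of $\re(e^{-i\kappa_0}u)$. We find that $u\ne0$ on
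$\overline D$ away from the Dirichlet sides. We also find that $u_t\ne0$ on the
Dirichlet sides, including their corners, except at $P$.

\medskip
\noindent{\it Behavior at $P$ and at infinity.}
In type I we first reflect across the free side. In both types a neighborhood of
$P$ is now a disc slit along a Dirichlet ray. Put $\sigma=-1$ in type I and
$\sigma=1$ in type II. Introduce the conformal coordinate $\xi=\xi_1+i\xi_2$ with
$\xi^2=\sigma(s-\ell+it)$ and $\xi_2>0$. Then $\Delta_\xi u+4|\xi|^2u=0$, and
$u=0$ on $\xi_2=0$. So $u$ is analytic and odd in $\xi_2$. As
$\sigma\partial_s=(\xi_1\partial_{\xi_1}-\xi_2\partial_{\xi_2})/2|\xi|^2$, we get
\begin{equation}\label{tip}
u=\xi_2\big(c+O(|\xi|)\big),\qquad
u_s=-\frac{\sigma\xi_2}{2|\xi|^2}\big(c+O(|\xi|)\big).
\end{equation}
Hopf's lemma gives $\re c>0$, and also $\im c>0$ if $\kappa>0$. The first formula
for $dF_2$ in (\ref{defF}) is conformally invariant. Therefore $F$ is analytic in
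$\xi$, and at $P$
\begin{equation}\label{tangent}
dF=e^{i\ell}\,(c\,d\xi_2,\ -\bar c\,d\xi_1).
\end{equation}

In type II, separation of variables in $S$ gives
\begin{equation}\label{series}
u=\sum_{\mu\in(2\Z+1)\nu}c_\mu\, e^{i\mu s-t\sqrt{\mu^2-1}},\qquad c_\mu\in\R .
\end{equation}
Here $c_\nu+c_{-\nu}>0$, because this number is a positive multiple of
$\int_0^wu_1(s,1)\cos\nu s\,ds$.

\medskip
\noindent{\it Absence of branch points.}
We use the following comparison principle. Let $\psi$ be a real solution of
(\ref{helm}) which is smooth on $\overline D\setminus\{P\}$, is of class $H^1$
away from $P$, and satisfies the same conditions as $u$ on the horizontal sides.
Suppose that $\psi\ge0$ on the vertical sides, and that near $P$ it is either
nonnegative or of class $H^1$. Then $\psi\ge0$ in $D$. Indeed, its negative part
$\psi_-$ lies in $V$ and satisfies $\int|\nabla\psi_-|^2=\int\psi_-^2$. It is
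therefore zero or a minimizer, and minimizers do not vanish on the vertical sides.

Put $v=\im(e^{-i\kappa}u)$. On the right side we have $u_s=ie^{i\kappa}v_s$.
Consider the condition
\begin{equation}\label{star}
v_s\ge0\quad\text{on the right side}.
\end{equation}

In type I, $v$ vanishes on the right side and is nonpositive on the left side. The
comparison principle gives $v\le0$, so (\ref{star}) holds. Next,
$\partial_su_2\ge0$ on the left side because $u_2\ge0$ vanishes there. The same
inequality holds on the right side by (\ref{star}) and near $P$ by (\ref{tip}).
Hence it holds throughout $D$. Consequently $\im\alpha=\partial_su_2+u_1>0$ away
from the Dirichlet sides.

In type II, assume (\ref{star}) and take $\psi=-\partial_su_1$. It vanishes on the
left side. It is nonnegative on the side $s=w$, where $u_1=0$, on the right side
by (\ref{star}), and near $P$ by (\ref{tip}). Hence $\psi\ge0$, and
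$\re\alpha=\partial_su_1-u_2<0$ wherever $u_2>0$. Away from the Dirichlet sides,
$u_2$ vanishes only on the left side, and there $\im\alpha\ge u_1>0$.

On the Dirichlet sides $u_t\ne0$, and at $P$ we have (\ref{tangent}). The next
proposition records what has been shown.

\begin{pro}\label{pro2}
For each $(\ell,a)$ there is a unique $b$ with $\Lambda=1$. The normalized
minimizer satisfies $u_1>0$ and $u_2\ge0$. It depends continuously on $(\ell,a)$,
and it is a positive multiple of $u_0$ at the limiting value of $\ell$. For
non-limiting $\ell$, condition {\rm(\ref{star})} always holds in type I. Whenever
it holds, $F$ is an immersion of $\overline D$, with the coordinate $\xi$ used at
$P$.
\end{pro}

\subsection{Closing up by reflections}

To each side $e$ we assign an orthogonal involution $\rho_e$ of $\C^2$. A
Dirichlet side receives $h=\diag(-1,1)$ and the free side receives $-h$. A
vertical side $s=s_0$ receives
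\[
r_{s_0}(z_1,z_2)=\big(e^{2i(s_0+\kappa_0)}\bar z_1,\
-e^{2i(s_0-\kappa_0)}\bar z_2\big).
\]
The maps $r_{s_0}$ commute with $\pm h$, and
\begin{equation}\label{rot}
r_{s_0}r_0=\diag\big(e^{2i(s_0+\kappa_0)},e^{2i(s_0-\kappa_0)}\big).
\end{equation}

Substitute the reflection rules for $u$ into (\ref{defF}). This shows that the
continuation of $F$ across $e$ is given by $\rho_e$, followed by a translation in
$z_2$. The translation is zero exactly when $\rho_e$ fixes $F(e)$ pointwise. On a
Dirichlet side this is automatic. On the free side $F_2$ is constant, and on a
vertical side $F_2$ moves parallel to $ie^{i(s_0-\kappa_0)}\R$. So the conditions
are
\begin{equation}\label{period}
\begin{split}
F_2&=0\quad\text{on the free side},\\
\re\big(e^{-i(s_0-\kappa_0)}F_2\big)&=0\quad\text{on each vertical side},
\end{split}
\end{equation}
and it is enough to check each of them at one point of the side.

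Suppose that (\ref{star}) and (\ref{period}) hold and that the group $G$ generated
by the $\rho_e$ is finite. In type II add to $\overline D$ a vertex at
$t=\infty$. Let $\Sigma$ be the quotient of $G\times\overline D$ by the relations
$(g,y)\sim(g\rho_e,y)$ for $y\in e$, and put $F(g,y)=gF(y)$. Then $\Sigma$ is a
closed connected surface. At the vertex between sides $e$ and $e'$, the number of
copies of $D$ that meet is twice the order of $\rho_e\rho_{e'}$.

Two copies meet along a side and four at a right angle. They fill a Euclidean
disc, on which $F$ is the map (\ref{defF}) of the reflected function $u$. At $P$,
four copies meet in type I and two in type II. They fill a disc in the coordinate
$\xi$, on which $\theta=2\ell+2\sigma\re\xi^2$ is harmonic. Propositions
\ref{pro1} and \ref{pro2} now give the following.

\begin{pro}\label{pro3}
Under these assumptions $F:\Sigma\to\C^2$ is a real analytic Hamiltonian
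stationary Lagrangian immersion, away from the copies of the vertex at infinity in
type II. Its mean curvature vanishes exactly at the copies of $P$. The surface
$\Sigma$ is orientable if and only if there is a homomorphism $G\to\{\pm1\}$
sending every $\rho_e$ to $-1$.
\end{pro}

\begin{rem}\label{orient}
Such a homomorphism exists if $\kappa=0$ or $\kappa=\pi/6$. By {\rm(\ref{rot})},
every element of $G$ then has the form $\diag(\beta_1,\beta_2)\,r_0^{\,\epsilon}$
with $(\beta_1/\beta_2)^6=1$. We send it to $(-1)^\epsilon(\beta_1/\beta_2)^3$.
\end{rem}

\section{Proof of Theorem \ref{thm1}}

The conditions are necessary. The normal bundle of a Lagrangian immersion is
isomorphic to $T\Sigma$, so $T\Sigma\oplus T\Sigma$ is trivial. Hence $w_1^2=0$
and $\chi(\Sigma)$ is even. On a sphere the harmonic form $d\theta$ would vanish,
and we would have a closed minimal surface in $\C^2$.

The surfaces (\ref{lw}) with $C=1$ and weights $(1,1)$ and $(1,2)$ are a torus and
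a Klein bottle, both generically embedded. It remains to treat $\chi=-2j$ for
$j\ge1$. We use polygons of type I.

\subsection{The period problem}

Assume that $\sin(a-\kappa)<0$. Normalize $F_2$ to vanish on the free side. Then
$F_2(a,0)=0$, so (\ref{period}) holds on the right side too. The one remaining
condition is the vanishing of
\[
\Pi(\ell)=\re F_2(0,t),
\]
which does not depend on $t$. This number is obtained by integrating $dF_2$ from
$(a,0)$ along the right side and the bottom. By Proposition \ref{pro2} it is
continuous for $0<\ell<a$.

First integrate $dF_2$ along the Dirichlet part of the top. This gives
\[
\Pi(\ell)=\int_0^\ell\big(\partial_tu_1\cos s+\partial_tu_2\sin s\big)(s,0)\,ds .
\]
There $\partial_tu_1<0$ and $\partial_tu_2\le0$. Hence $\Pi(\ell)<0$ for
$0<\ell\le\pi/2$.

Next put
\begin{equation}\label{M}
M(t)=\int_0^ae^{is}\,\bar u(s,t)\,ds,\qquad -b\le t\le0 .
\end{equation}
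Then $M(-b)=0$, and by (\ref{defF})
\begin{equation}\label{Mprime}
F_2(0,t)-F_2(a,t)=M'(t)\qquad(-b<t<0).
\end{equation}
On the right side we have $\alpha=ie^{i\kappa}(v_s+|u|)$, and therefore
\[
\partial_t\re F_2(a,t)=\sin(a-\kappa)\,(v_s+|u|)(a,t).
\]
Take real parts in (\ref{Mprime}) and integrate over $(-b,0)$. Using $F_2(a,0)=0$
and then (\ref{star}), we find
\[
\begin{split}
b\,\Pi(\ell)&=-\sin(a-\kappa)\int_{-b}^0(t+b)(v_s+|u|)(a,t)\,dt+\re M(0)\\
&\ge|\sin(a-\kappa)|\int_{-b}^0(t+b)\,|u(a,t)|\,dt-|M(0)| .
\end{split}
\]
As $\ell\to a$, the function $u$ converges in $H^1$ to a positive multiple of
$u_0$, and its traces converge in $L^2$. So $M(0)\to0$, while the last integral
has a positive limit. Thus $\Pi(\ell)>0$ for $\ell$ near $a$. The intermediate
value theorem gives:

\begin{pro}\label{pro4}
If $\sin(a-\kappa)<0$, there is $\ell\in(\pi/2,a)$ for which {\rm(\ref{period})}
holds on the polygon of type I.
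\end{pro}

\subsection{Completion of the proof}

Fix $j\ge1$. We make one of the two choices
\[
\text{(i)}\quad \kappa=0,\ \ a=2\pi-\frac{\pi}{2j};\qquad\qquad
\text{(ii)}\quad \kappa=\frac{\pi}{4j},\ \ a=2\pi-\frac{\pi}{4j}.
\]
In both cases $a-\kappa=2\pi-\pi/2j$, so Proposition \ref{pro4} applies. By
(\ref{rot}), the map $r_ar_0$ is the scalar $e^{-i\pi/j}$ in case (i) and is
$\diag(1,e^{-i\pi/j})$ in case (ii). In either case $h$, $-h$ and $r_ar_0$
generate a group of order $4j$. It has index two in $G$, so $|G|=8j$.

Proposition \ref{pro3} gives a Hamiltonian stationary immersion of a closed
surface $\Sigma$. This surface is tiled by $8j$ pentagons, with four at each
vertex. Hence
\[
\chi(\Sigma)=8j\Big(1-\frac52+\frac54\Big)=-2j .
\]
In case (i), $\Sigma$ is orientable by Remark \ref{orient} and has genus $j+1$. In
case (ii) we have $(r_ar_0)^j=-h$. A product of an even number of the $\rho_e$
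thus equals one of them, and $\Sigma$ is non-orientable.

Finally we show that $F$ is generically one-to-one. Identify two points of
$\Sigma$ when the germs of $F$ at these points have the same image. By
analyticity, this factors $F$ into a finite covering followed by a generically
one-to-one immersion.

Suppose the covering is nontrivial. The zeros of $H$ form the orbit of $P$, and
the stabilizer of $P$ is $K=\{\pm1,\pm h\}$. So some $g\in G\setminus K$ preserves
the image germ at $P$. By (\ref{tangent}), the tangent plane there is the sum of a
real line in $\C\times\{0\}$ and a real line in $\{0\}\times\C$. Since $g$
preserves both coordinate axes, it acts on this plane in the same way as some
$k\in K$. Then $k^{-1}g$ is an isometry of the germ whose differential is the
identity, so it fixes the germ pointwise. But the fixed set of a nontrivial
element of $G$ is at most a plane, and the germ is not planar because
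$H\not\equiv0$. This contradiction finishes the proof of Theorem \ref{thm1}.

\begin{rem}
These surfaces pass $2j$ times through the origin, so they are not embedded. An
orientable closed embedded Lagrangian surface in $\C^2$ is necessarily a torus. We
do not know whether there are embedded non-orientable closed Hamiltonian
stationary surfaces.
\end{rem}

\section{Proof of Theorem \ref{thm2}}

We use polygons of type II with
\[
\kappa=\frac\pi6,\qquad w=\frac{\pi(p-q)}{2(p+q)},\qquad\text{so that}\quad
\nu=\frac{p+q}{p-q}.
\]
By (\ref{series}), $dF_2$ decays exponentially in $S$. We normalize $F_2$ to tend
to zero as $t\to\infty$. Then (\ref{period}) holds on the two unbounded sides. The
remaining condition is the vanishing of
\[
\Pi(\ell,a)=\re\big(e^{-i(a-\kappa)}F_2(a,t)\big).
\]
This number does not depend on $t$. It is continuous in $(\ell,a)$ for $\ell>0$,
as one sees by integrating $dF_2$ along the left side and the bottom and using
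(\ref{series}).

On the left side $\partial_tF_2=-i(\partial_su_2+u_1)$ and $\partial_su_2\ge0$.
Therefore
\[
F_2(0,t)=iy(t),\qquad y(t)\ge\int_t^\infty u_1(0,t')\,dt' .
\]
Define $M$ by (\ref{M}). Formula (\ref{Mprime}) still holds, and integrating it
over $(-b,0)$ gives
\begin{equation}\label{per2}
b\,\Pi=\sin(a-\kappa)\int_{-b}^0y\,dt-\re\big(e^{-i(a-\kappa)}M(0)\big).
\end{equation}

We now choose the parameters. Let $a$ range over $[\pi+\kappa,\pi+\kappa+1]$. For
$u_0$, the function $v_s$ equals $(\kappa/a)\sin(-\pi t/b)$ on the right side. It
is positive in the interior of that side and has simple zeros at both ends. For
every $\ell$, the function $v_s$ vanishes at both ends. As $\ell\to0$, we have
smooth convergence near the right side, uniformly in $a$. So there is
$\ell_0\in(0,w)$ such that (\ref{star}) holds whenever $\ell\le\ell_0$.

At $a=\pi+\kappa$, formula (\ref{per2}) reads
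\[
b\,\Pi(\ell_0,\pi+\kappa)=\re M(0)
=\int_0^{\ell_0}(u_1\cos s+u_2\sin s)(s,0)\,ds>0 .
\]
Fix a rational multiple $a$ of $\pi$, slightly larger than $\pi+\kappa$, for which
$\Pi(\ell_0,a)>0$. Now $\sin(a-\kappa)<0$. As $\ell\to0$ we have $M(0)\to0$, while
\[
\int_{-b}^0y\,dt\ge\int_{-b}^0(t+b)\,u_1(0,t)\,dt
\]
and the right hand side has a positive limit. By (\ref{per2}), $\Pi(\ell,a)<0$ for
small $\ell$. Hence $\Pi(\ell,a)=0$ for some $\ell\in(0,\ell_0)$.

Since $a$, $w$ and $\kappa$ are rational multiples of $\pi$, the group $G$ is
finite. Proposition \ref{pro3} and Remark \ref{orient} give a closed orientable
surface $\Sigma$ and a continuous map $F$. It is a Hamiltonian stationary
immersion outside the finite set $Z$ of copies of the vertex at infinity.

We next identify the singularities. By (\ref{rot}),
\[
r_wr_0=-e^{2iw}=e^{2\pi ip/(p+q)},
\]
which has order $p+q$. So $2(p+q)$ copies of $S$ surround a point of $Z$. They
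form a half cylinder on which $s$ has period $2(p+q)w=\pi(p-q)$. Thus
\[
re^{i\varphi}=\exp\Big(\frac{2i(s+it)}{p-q}\Big)
\]
is an isothermal coordinate centered at the point, and it extends the conformal
structure. In this coordinate
\[
e^{-t\sqrt{\nu^2-1}}=r^{\sqrt{pq}},\qquad (1+\nu)s=p\varphi,\qquad
(1-\nu)s=-q\varphi .
\]
Apply (\ref{sep}) to each term of (\ref{series}). The terms $\mu=\pm\nu$
contribute $r^{\sqrt{pq}}(e^{ip\varphi}A+e^{-iq\varphi}B)$, where
\[
A=\big(c_\nu,\ -i\sqrt{q/p}\;c_{-\nu}\big),\qquad
B=\big(c_{-\nu},\ i\sqrt{p/q}\;c_\nu\big).
\]
These vectors are Hermitian orthogonal, and
\[
p|A|^2=q|B|^2=p\,c_\nu^2+q\,c_{-\nu}^2>0 .
\]
The sum of the other terms is $O(r^m)$ for some $m>\sqrt{pq}$, with the
corresponding derivative bounds. This is the expansion in Definition \ref{def2}.
The other points of $Z$ are obtained by applying elements of $G$, which are
unitary or anti-unitary. They are singularities of the same type.

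It remains to check stationarity across $Z$. Let $f$ be a smooth function on
$\C^2$ and let $X=J\nabla f$ be its Hamiltonian vector field. Let $\Sigma_T$ be
obtained from $\Sigma$ by removing the part $t>T$ of each half cylinder, and let
$\eta$ be its outward conormal. Then
\[
\int_{\Sigma_T}\operatorname{div}_\Sigma X
=\int_{\partial\Sigma_T}\langle X,\eta\rangle
-\int_{\Sigma_T}\langle d\theta,df\rangle .
\]
The last integral vanishes, because $d\theta$ is harmonic and
$\partial_t\theta=0$ on $\partial\Sigma_T$. The boundary integral tends to zero as
$T\to\infty$, because the length of $\partial\Sigma_T$ does. The first variation
of area is therefore zero, and Theorem \ref{thm2} follows.

\begin{rem}
The question in {\rm\cite{gor}} also mentions Calabi--Yau and K\"ahler--Einstein
ambient spaces. Our surfaces project to every flat complex two-torus. In
$\C\mathbb P^2$ the problem is easier, and the circle action suffices, as in
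{\rm\cite{mi}}. Consider the Lagrangian surface
\[
[x_0:\sqrt q\,x_1e^{ips}:\sqrt p\,x_1e^{-iqs}],\qquad [x_0:x_1]\in\R\mathbb P^1 .
\]
It is immersed for $x_1\ne0$ and has conical points of type $(p,q)$ at
$[1:0:0]$. Its mean curvature form is closed, is invariant under the circle
action, and is odd under $s\mapsto-s$. So it is a constant multiple of $ds$, and
it is harmonic because the metric is diagonal and independent of $s$.
\end{rem}

\end{document}
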